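\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}\def\R{\mathbf{R}}\def\C{\mathbf{C}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}\def\fh{\mathfrak{h}}
\def\ra{\rightarrow}\def\eps{\varepsilon}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\Ext{\operatorname{Ext}}
\def\ext{\operatorname{ext}}\def\Stab{\operatorname{Stab}}\def\gr{\operatorname{gr}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\coh{\operatorname{coh}}
\def\GL{\widetilde{\mathrm{GL}}{}_2^+}\def\pt{\mathrm{pt}}
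\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We bound the least mass of a complex on a K3 surface by its self-extensions, compatibly with finite groups of symmetries. We apply this to the autoequivalences of arbitrary Enriques and K3 surfaces.
\end{abstract}

\title[Mass and equivalences]{Mass and equivalences of derived categories of K3 and Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An equivalence between derived categories of projective schemes has a kernel, by Orlov \cite{Orl97} in the smooth case and Ballard \cite{Bal09} in general. Knowing this, one would like to list the kernels. On a K3 or an Enriques surface, cohomology is of limited help, since a very long complex can have the Mukai vector of the diagonal. What we do know about the image of a point or of a curve is that it has few self-extensions. So we are led to a more basic question. Does a complex with few self-extensions become small when it is looked at in the right way?

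Bridgeland's stability conditions give the question a meaning. Let $X$ be a complex projective K3 surface and let $\Stab^\dagger$ be the distinguished component of its space of stability conditions \cite{Bri08}. The size of a complex $E$ at $\sigma\in\Stab^\dagger$ is its mass $m_\sigma(E)$. We fix the scale by calling $\sigma$ \textbf{normalized} if the real and imaginary parts of its central charge are orthonormal for the Mukai pairing. Bridgeland conjectured that $\Stab^\dagger$ is preserved by all autoequivalences and is simply connected. Bayer and Bridgeland proved the following in \cite{BB17}.

\begin{thm}
If $X$ has Picard rank one, then $\Stab^\dagger$ is contractible and is preserved by every autoequivalence of $D^b_{\coh}(X)$.
\end{thm}

Their proof shrinks the image of a point. Our main result shrinks any complex, in any Picard rank, and respects symmetries.

\begin{thm}\label{thm:1}
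Let $X$ be a complex projective K3 surface. For every $E\in D^b_{\coh}(X)$,
\[
 \inf_\sigma\, m_\sigma(E)^2\ \le\ 2\sum_{i\in\Z}\dim\Ext^i(E,E),
\]
where $\sigma$ runs over the normalized points of $\Stab^\dagger$. If $G$ is a finite group of autoequivalences with $gE\cong E$ for all $g\in G$, the same holds with $\Stab^\dagger$ replaced by any connected component of its $G$-fixed locus.
\end{thm}

The order of growth is the right one: a stable object with Mukai vector $v$ has squared mass at least $v^2$ everywhere, and its self-extensions have dimension $v^2+4$. A refinement of the theorem gives control of equivalences.

\begin{thm}\label{thm:2}
Let $G$ be a finite group of automorphisms of $X$. The $G$-fixed locus of $\Stab^\dagger$ is connected, and it is preserved by every autoequivalence which commutes with $G$.
\end{thm}

Now let $Y=X/\iota$ be an Enriques surface. Its autoequivalences, modulo tensoring with $\omega_Y$, are those of $X$ which commute with $\iota^*$, modulo $\iota^*$; see \cite{BM17,Plo07}. Their action on cohomology is studied in \cite{MMS09}. We obtain the part that cohomology does not see. Write $T_S$ for the twist along a spherical object $S$.

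\begin{cor}\label{cor:1}
Let $Y=X/\iota$ be any complex Enriques surface. The group of autoequivalences of $D^b_{\coh}(X)$ which commute with $\iota^*$ and act trivially on cohomology is generated by the shift $[2]$, the functors $T_S^2$ with $\iota^*S\cong S$, and the functors $(T_ST_{\iota^*S})^2$ with $\Ext^*(S,\iota^*S)=0$.
\end{cor}

For trivial $G$, theorem \ref{thm:2} is the first half of Bridgeland's conjecture. We prove nothing about simple connectedness. Two recent preprints address complementary questions: \cite{Comp} shows that the autoequivalences permute the components of the stability space transitively, and \cite{Contr} concerns contractibility.

Several of our ideas have a history. Moving a stability condition to simplify an object is the method of \cite{BB17}; see also \cite{BDL21}. Away from the root hyperplanes, we bound the gradient of the mass from below. This estimate is a relative of Mukai's lemma \cite{Muk87} and an analogue of Riera's estimate for geodesic lengths \cite{Rie05}. The real difficulty is that a minimizing sequence can run into the hyperplanes, where an ADE configuration of spherical objects becomes massless, as in \cite{BPPW22}. There we define a local intersection number, and show that it is non-negative unless some direction decreases the mass. We find the direction by maximizing a ratio, in the spirit of Kempf \cite{Kem78}. The argument uses Amiot's Serre duality for quotient categories \cite{Ami09} and a tilting step adapted from Hara and Wemyss \cite{HW22}.

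The paper runs as follows. Section \ref{sec:prelim} collects what we need about stability conditions. In section \ref{sec:light}, we describe them near the root hyperplanes. Section \ref{sec:filt} builds a local model out of filtered modules, and section \ref{sec:sub} proves a positivity criterion for subadditive functions on it. The local intersection number is the subject of section \ref{sec:int}. Theorem \ref{thm:1} is proved in section \ref{sec:mass}, and the applications in section \ref{sec:equiv}.

\section{Preliminaries}\label{sec:prelim}

Categories and functors are $\C$-linear, and we use dg enhancements without comment. Put $\cD=D^b_{\coh}(X)$ and $\ext^*(E)=\sum_i\dim\Ext^i(E,E)$. Let $\Lambda$ be the algebraic Mukai lattice. It is even, has two positive directions, and $\an{v(E),v(F)}=-\chi(E,F)$. A root is a vector of square $-2$. A stability condition $\sigma$ has a slicing $\cP_\sigma$ and a central charge $Z=\an{\Omega,-}$ with $\Omega\in\Lambda_\C$. The vectors $\Omega$ whose real and imaginary parts span a positive plane form two components. Let $P^+$ be the one containing $e^{i\omega}$ for ample $\omega$, and let $P_0^+\subset P^+$ be the complement of the root hyperplanes. We use the following facts.

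\begin{enumerate}[(S1)]
\item The map $\Stab^\dagger\ra P_0^+$ is a normal covering. Its deck group consists of the autoequivalences which preserve $\Stab^\dagger$ and act trivially on cohomology. For $\omega$ ample with $\omega^2>2$, there are points $\sigma_{\beta,\omega}$ over $e^{\beta+i\omega}$, varying continuously, for which all $\cO_x$ are stable of phase one. For rational $\beta,\omega$, the heart is the tilt of the category of coherent sheaves at slope $\beta\cdot\omega$. See \cite{Bri08}.
\item A stable object has $v^2\ge-2$. For each $\sigma\in\Stab^\dagger$, each root is the Mukai vector of a semistable object. For generic $\sigma$ this is \cite[Theorem 2.15]{BM14}, and it persists on walls.
\item Fix $E$ and $\sigma$. For $\sigma'$ near $\sigma$, the Harder-Narasimhan filtration of $E$ for $\sigma'$ refines that for $\sigma$. Each $\sigma'$-stable factor is $\sigma$-semistable, and these factors partition the $\sigma$-stable factors of $E$. See \cite[Section 2]{BB17}.
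\item Every autoequivalence induces an orientation preserving Hodge isometry \cite{HMS09}. Every such isometry is induced by an autoequivalence preserving $\Stab^\dagger$ \cite[Proposition 7.9]{Har12}.
\end{enumerate}

Let $A_j$ be the stable factors of $E$, with phases $\phi_j$. Set
\[
 m=\sum_j|Z(A_j)|,\qquad q=\sum_j|Z(A_j)|e^{-2\pi i\phi_j},\qquad w=\sum_je^{-\pi i\phi_j}v(A_j)\in\Lambda_\C .
\]
By (S3), these are continuous in $\sigma$, and $m$ is differentiable with
\begin{equation}\label{eq:dm}
 dm=\Re\,dZ(w).
\end{equation}
Each $\GL$-orbit contains normalized points, unique up to rotation. By the normalized mass at $\sigma$ we mean the mass at these points. Changing the sign of the Mukai pairing on the complement of the positive plane of $\sigma$ gives a norm $\|\cdot\|$ on $\Lambda_\C$. If $\sigma$ is normalized, the projection of $w$ to the complexified positive plane is
\begin{equation}\label{eq:wplus}
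 w_+=\tfrac12(q\Omega+m\bar\Omega),\qquad\text{and}\qquad \an{w_+,\bar w_+}=\tfrac12(m^2+|q|^2).
\end{equation}

Until the end of section \ref{sec:mass}, $G$ is a finite group of autoequivalences and $\Sigma$ is a component of its fixed locus in $\Stab^\dagger$. The invariant part of $P^+$ is connected, and we remove from it a locally finite union of complex hyperplanes. So the invariant part of $P_0^+$ is connected and, by unique path lifting, $\Sigma$ covers it.

\section{Light objects}\label{sec:light}

Fix a normalized, $G$-invariant $\Omega_0\in P^+$, which may lie on root hyperplanes. Put $Z_0=\an{\Omega_0,-}$. The real kernel $V$ of $Z_0$ is Euclidean for $(\,,)=-\an{\,,}$. Let $\Gamma$ be the finite set of roots in $V$, let $\fh$ be its span, and write $V=V'\oplus\fh$ orthogonally. The set $\Gamma$ may be empty. Up to $\GL$, nearby invariant central charges are the $Z=Z_0+W$, where $W:V\ra\C$ is invariant and is extended by zero on the positive plane.

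If $v\in\Lambda$ and $v^2\ge-2$, then
\begin{equation}\label{eq:supp}
 \|v\|^2\le 2|Z_0(v)|^2+2 .
\end{equation}
Call such a $v\ne0$ \textbf{light} if it lies in $\Gamma$, and \textbf{heavy} otherwise; likewise for stable objects. Heavy vectors have $Z_0(v)\neq0$, and only finitely many have $|Z_0(v)|$ below a given bound. So there are $c_0,C>0$ and a small ball $B$ of invariant $W$ on which
\[
 |Z(v)|<c_0\ \text{ for light }v,\qquad |Z(v)|>c_0\ \text{ and }\ \|v\|\le C|Z(v)|\ \text{ for heavy }v.
\]
These choices depend only on the lattice, the action of $G$, and $\Omega_0$. Let $B^\circ\subset B$ consist of the $W$ vanishing on no element of $\Gamma$. Fix a component $U$ of the preimage of $B^\circ$ in $\Sigma$.

\begin{lem}\label{lem:N}
The objects all of whose $\sigma$-stable factors are light form a thick subcategory $\cN\subset\cD$, independent of $\sigma\in U$.
\end{lem}

\proof By (S3), membership is locally constant in $\sigma$. Indeed, a stable object assembled from light ones has class in $V$, and a semistable object with a heavy factor has $|Z|>c_0$. Now take $W$ real. The light stable objects of phase one are simple in the heart $\cP_\sigma((0,1])$. They generate a Serre subcategory, and $\cN$ consists of the complexes with cohomology in it. \qed

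Each $\sigma\in U$ therefore restricts to a stability condition on $\cN$, with central charge $W|_\fh$.

\begin{defn}
A heart $\cH\subset\cN$ is \textbf{accessible} if $\cH=\cN\cap\cP_\sigma((\phi,\phi+1])$ for some $\sigma\in U$ and $\phi\in\R$.
\end{defn}

Such a heart has finite length, because $\Gamma$ is finite. Its simple objects $S_i$ are stable and are permuted by $G$. Their classes $\alpha_i$ lie in a half-space and satisfy $(\alpha_i,\alpha_j)\le0$ for $i\ne j$. By (S2), every element of $\Gamma$ is, up to sign, the class of an object of $\cH$. Hence the $\alpha_i$ form a base of $\Gamma$. Let $\varpi_i\in\fh$ be the dual basis.

\begin{lem}\label{lem:access}
Let $\cH$ be accessible.
\begin{enumerate}
\item Let $r\in\R$. For small invariant $W':V'\ra\C$ and small $a_i>0$, constant on $G$-orbits, there is a $\sigma\in U$ with $\cH\subset\cP_\sigma(r)$ and $W=W'+e^{\pi ir}\sum a_i(\varpi_i,-)$.
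\item If $\cU\subset\cH$ is a $G$-invariant torsion class, the tilt $\an{\cU^\perp,\cU[-1]}$ is accessible.
\end{enumerate}
\end{lem}

\proof The invariant stability functions on $\cH$, with values in a given half-plane, form a convex cone and vanish on no root. We may move within this cone, rotate $W|_\fh$, and vary $W'$. Such a path lifts to $U$. Since deformations of stability conditions on $\cN$ are unique, the lift restricts to the evident path. This gives (1).

If $\cU\neq0$, it contains a simple object, and so the Serre subcategory $\cH_J$ generated by an orbit $J$ of simple objects. Give these phase $1$ and the other simple objects phase $1/2$. For small $\delta$, the heart $\cH'$ attached to $(-\delta,1-\delta]$ is the tilt at $\cH_J$. The heart we want is the tilt of $\cH'$ at $\cU\cap\cH'$, so we repeat. At each step some positive roots become negative. They are classes of objects of $\cU$, so they were positive for $\cH$. The process stops after at most $|\Gamma|/2$ steps. \qed

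A \textbf{ray} is a lift $\sigma_\eps\in U$ of a path $Z_0+\eps W$, with $0<\eps\le1$ and $W\in B^\circ$. It is \textbf{real} if $W$ is real. It is \textbf{aligned} at $(\cH,r)$ if it is as in lemma \ref{lem:access}(1). A real ray is aligned with $r=1$.

\begin{lem}\label{lem:ray}
Let $E\in\cD$. Along a ray, $m_{\sigma_\eps}(E)\le e^{C|W|}m_{\sigma_1}(E)$. The Harder-Narasimhan filtration of $E$ is constant for small $\eps$, and its phases converge. Let $E_r$ be the part of it with limit phase $r$, and put
\[
 m_0=\sum_r|Z_0(E_r)|,\qquad w_0=\sum_re^{-\pi ir}v(E_r).
\]
Then $m_{\sigma_\eps}(E)=m_0+\eps\Re W(w_0)+O(\eps^2)$. The number $m_0$ lies in a closed discrete subset of $\R$ depending only on $\Lambda$ and $\Omega_0$.
\end{lem}

\proof In \eqref{eq:dm}, light factors contribute positively to $dm/d\eps$, and heavy ones contribute at least $-C|W|m$. This gives the bound. So the classes of all stable factors along the ray lie in a finite set. Whether two of these classes have $\R$-proportional central charges is independent of $\eps$, once $\eps$ is small. By (S3), the filtration is then locally constant, hence constant. The central charge of each factor is affine in $\eps$, which gives the convergence and the expansion. Finally, $m_0$ is a sum of numbers $|Z_0(v)|$ with $v$ heavy. \qed

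We say that a morphism $E_r\ra E_{r'}[k]$ has \textbf{degree} $k+r'-r$.

\begin{lem}\label{lem:vanish}
Non-zero morphisms $E_r\ra E_{r'}[k]$ in $\cD$ have degree in $[0,2]$. If the ray is aligned at $(\cH,r_0)$, then $\Hom(E_r,S_i[j])=0$ unless $r\le r_0+j\le r+2$. If the ray is real, all morphisms $E_r\ra E_{r'}[k]$ of negative degree in $\cD/\cN$ vanish.
\end{lem}

\proof The first two claims follow from semistability for small $\eps$ and Serre duality. On a real ray $\Im Z$ is constant, and so is the heart $\cA=\cP_{\sigma_\eps}((0,1])$. Its t-structure descends to $\cD/\cN$, with heart $\cA/\cH$. It is then enough to show that $\Hom_{\cA/\cH}(A,A')=0$ when $A,A'\in\cA$ are semistable for all small $\eps$, with limit phases $r>r'$.

The image of a morphism is represented both by a quotient $A_1$ of $A$ and by a subobject of $A'$, and these have the same $Z_0$. If it is non-zero, its phase is at least $r$ and at most $r'$, which is absurd. So $Z_0(A_1)=0$. Then $A_1$ has phase one and its mass tends to zero, so $A_1\in\cH$. \qed

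\section{Filtered modules}\label{sec:filt}

Let $\cT$ be the derived category of dg modules over $\cN$ whose values have finite-dimensional total cohomology. Restriction of $\Hom^\bullet(-,E)$ defines an exact functor $\rho:\cD\ra\cT$, which identifies $\cN$ with the perfect modules. As $\cN$ is Calabi-Yau of dimension two, there is a natural duality $\Hom(N,Q)^*\cong\Hom(Q,N[2])$ for $N\in\cN$ and $Q\in\cT$. By Yoneda's lemma and this duality, $\rho$ is bijective on morphisms from or to $\cN$. Each element of $G$ acts on $\cT$. Define $[Q]\in\fh$ by $([Q],v(N))=\chi(Q,N)$ for $N\in\cN$. Then $[\rho E]$ is the projection of $v(E)$ to $\fh$.

Choose an accessible heart $\cH$. We may view $\cT$ as the category of finite-dimensional minimal modules over the minimal $A_\infty$-algebra $\Ext^*(\bigoplus S_i,\bigoplus S_i)$. This algebra lives in non-negative degrees and is semisimple in degree zero. Let $F_i$ be its one-dimensional modules, shifted so that $\Hom^*(F_i,S_i)$ is in degree zero. Thus $[F_i]=\varpi_i$. The bar complex gives
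\begin{equation}\label{eq:silt}
 \Hom(F_i,F_l[k])=0\quad\text{for }k>0.
\end{equation}
Filtering a minimal module by degree writes each $Q\in\cT$ as an iterated extension of the $F_i[j]$, with multiplicities $\dim\Hom(Q,S_i[j])$. We say that $Q$ has \textbf{terms} in $[a,b]$ if only $j\in[a,b]$ occur.

\begin{lem}\label{lem:trunc}
If $Q$ has terms in $[a,b]$, there is a triangle $Q'\ra Q\ra N[a]$ in which $N\in\cH$ represents $\Hom(Q,-[a])$ on $\cH$, and $Q'$ has terms in $[a+1,\max(b,a+1)]$.
\end{lem}

\proof An object $N\in\cH$ with simple top $S_i$ satisfies $([N],[N])\le2\dim\End N\le2([N],\varpi_i)$. Its length is therefore bounded, and one of maximal length is projective. So $\cH$ is the module category of a finite-dimensional algebra, and the left exact functor $\Hom(Q,-[a])$ is represented by some $N$. The map $\Hom(N,S_i)\ra\Hom(Q,S_i[a])$ is bijective. The map $\Ext^1(N,S_i)\ra\Hom(Q,S_i[a+1])$ is injective, since an extension to which the universal map lifts is split. The long exact sequence of $\Hom(-,S_i)$ finishes the proof. \qed

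By iteration, for each large $n$ there is a triangle
\begin{equation}\label{eq:deep}
 Q^{(n)}\ra Q\ra N,\qquad N\in\cN,\quad Q^{(n)}\text{ a sum of objects }F_i[n].
\end{equation}
By \eqref{eq:silt}, $\Hom(Q_1,Q)=\Hom(Q_1,N)$ for $n\gg0$. So $\cT$ is Hom-finite.

\begin{lem}\label{lem:presilt}
Suppose that $Q\in\cT$ is $G$-invariant up to isomorphism and that $\Hom(Q,Q[k])=0$ for $k>0$. Then, for some accessible heart, $Q$ is a sum of objects $F_i[1]$.
\end{lem}

\proof Let $Q$ have terms in $[a,b]$ with $a<b$, and take $N,Q'$ from lemma \ref{lem:trunc}. The kernel $\cU$ of the right exact functor $\Hom(Q,-[b])$ on $\cH$ is an invariant torsion class. It contains $N$, since $\Hom(Q,Q[b-a])$ and $\Hom(Q,Q'[b-a+1])$ vanish. Hence $\Hom(Q,-[a])$ vanishes on $\cU^\perp$. So $Q$ has terms in $[a+1,b]$ for the heart $\an{\cU^\perp,\cU[-1]}$, which is accessible by lemma \ref{lem:access}. Continue until $a=b$, and then shift the heart. \qed

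Next we record phases. Fix a non-empty, locally finite set of \textbf{labels} $I\subset\R$ with $I+1=I$, and write $r^-$ for the predecessor of $r$. A filtered object $M$ is a dg diagram
\[
 \cdots\ra M^{\ge r}\ra M^{\ge r^-}\ra\cdots
\]
which vanishes for $r\gg0$ and is constant for $r\ll0$. The constant value is its total object, and $M_r=\gr_rM$ are its graded pieces. Let $\cF$ and $\cF_\cD$ be the triangulated categories of filtered objects of $\cT$ and of $\cD$. Both contain the thick subcategory $\cF_0$ of filtered objects of $\cN$ with zero total object. Set
\[
 \cC=\cF/\cF_0,\qquad\cC_\cD=\cF_\cD/\cF_0,\qquad\bar\cT=\cT/\cN.
\]
Changing the labels of pieces which lie in $\cN$, while respecting the order, does not change an object of $\cC$ or $\cC_\cD$.

Write $Q\{r\}$ for the filtered object with the single piece $Q$ at $r$, and $i_rQ$ for the cone of $Q\{r^-\}\ra Q\{r\}$. Let $M^\downarrow$ be obtained by moving each piece from $r$ to $r^-$. For $a\in\R$, let $M\an a$ be obtained by moving it to the least label $\ge r+a$. Put $\Theta M=M[1]\an1$. The complex $\Hom^\bullet(L\an a,M)$ is an iterated extension of the $\Hom^\bullet(L_r,M_{r'})$ with $r'-r\ge a$. We have adjunctions
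\begin{equation}\label{eq:adj}
 \Hom(M,i_rQ)=\Hom(M_r,Q),\qquad\Hom(i_rQ,M)=\Hom(Q,M_{r^-}[-1]).
\end{equation}
They descend to $\cC$ and $\bar\cT$, and to $\cC_\cD$ and $\cD/\cN$.

Objects of $\cF_0$ are perfect diagrams. The Nakayama functor sends $N\{r\}$ to the cone of the map from $N[2]\{r^-\}$ to the constant diagram $N[2]$. On $\cF_0$, it is therefore $\nu=(-)^\downarrow[3]$. We get a natural duality
\begin{equation}\label{eq:nu}
 \Hom_\cF(N,M)^*\cong\Hom_\cF(M,\nu N),\qquad N\in\cF_0,\ M\in\cF.
\end{equation}

\begin{lem}\label{lem:seq}
For $L,M\in\cF$ there is a long exact sequence, natural in $M$,
\[
 \cdots\ra\Hom_\cF(M,\nu L)^*\ra\Hom_\cF(L,M)\ra\Hom_\cC(L,M)\ra\Hom_\cF(M[1],\nu L)^*\ra\cdots.
\]
For $L,M\in\cF_\cD$, there is such a sequence with middle terms $\Hom_{\cF_\cD}(L,M)$ and $\Hom_{\cC_\cD}(L,M)$. It maps to the sequence of $\rho L,\rho M$, by the identity on the remaining terms.
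\end{lem}

\proof Call an object $n$-deep if it is an iterated extension of objects $F_i[j]\{r\}$ with $j\ge n$ or $r\le-n$. Given $N\in\cF_0$ and $M\in\cF$, every sufficiently deep $L'$ satisfies
\begin{equation}\label{eq:deepvan}
 \Hom(L',N)=0,\qquad\Hom(M,L')=0.
\end{equation}
For any $L$ and $n$, there is a triangle $L'\ra L\ra N$ with $L'$ $n$-deep and $N\in\cF_0$. For $L=Q\{r\}$, use \eqref{eq:deep}, leaving $Q^{(n)}$ at $r$ and moving the quotient to a very low label. For an extension $L_1\ra L\ra L_2$, choose $L_1'$ first. Then choose $L_2'$ so deep that $L_2'\ra L_1[1]$ lifts to $L_1'[1]$.

By \eqref{eq:deepvan}, the deep $L'$ are cofinal among maps to $L$ with cone in $\cF_0$. The cone $N'$ of a map between two of them is deep and lies in $\cF_0$. By \eqref{eq:nu} and \eqref{eq:deepvan}, $\Hom^*(N',M)$ vanishes in any given finite range of degrees once the depth is large. Hence $\Hom_\cC(L,M)=\Hom_\cF(L',M)$ for $L'$ deep enough. Also $\Hom(N,M)=\Hom(M,\nu N)^*=\Hom(M,\nu L)^*$. This gives the first sequence.

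For $L\in\cF_\cD$, the map $\rho L\ra N$ lifts to $L\ra N$. The argument used only morphisms from or to $\cF_0$, on which $\rho$ is bijective, so it applies again. \qed

\begin{prop}\label{prop:C}
The categories $\cC$ and $\bar\cT$ are Hom-finite and Krull-Schmidt, and $\bar\cT$ has finitely many indecomposable objects. For $L\in\cC$ and an $I$-graded object $Q$ of $\bar\cT$, there is a duality
\[
 \Hom(Q,\gr L[1])\cong\Hom(\gr L,Q)^*,
\]
natural in $Q$. For $Q=\gr M$, the images of $\Hom_\cC(M,L[1])$ and $\Hom_\cC(L,M)$ under $\gr$ are each other's annihilators.
\end{prop}

\proof Hom-finiteness follows from lemma \ref{lem:seq} and \eqref{eq:adj}. The categories $\cF$ and $\cT$ are idempotent complete. The categories $\cF_0$ and $\cN$ have bounded t-structures, so their $K_{-1}$ vanishes \cite{AGH19}. The quotients are then idempotent complete by \cite{Tho97}, hence Krull-Schmidt. By \eqref{eq:deep}, any finite set of indecomposable objects of $\bar\cT$ consists of summands of $\bigoplus F_i[n]$ for a single $n$. This bounds their number.

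Given the duality \eqref{eq:nu}, the functor $\nu[-1]$ is a Serre functor on $\cC$, provided that for all $L,M$ some map $L\ra N\in\cF_0$ is injective on $\Hom(M,-)$; see \cite[Theorem 1.3, Proposition 1.4]{Ami09}. Such maps were constructed in lemma \ref{lem:seq}. With \eqref{eq:adj}, this gives the duality. Apply $\Hom_\cC(L,-)$ to the triangle $M^\downarrow\ra M\ra\bigoplus i_rM_r$. We get the exact sequence
\[
 \Hom_\cC(L,M)\ra\Hom(\gr L,\gr M)\ra\Hom_\cC(L,M^\downarrow[1]).
\]
The connecting map of the triangle is the counit of the second adjunction in \eqref{eq:adj}. So the dual of the second arrow is, up to sign, $\gr:\Hom_\cC(M,L[1])\ra\Hom(\gr M,\gr L[1])$. \qed

\section{Subadditive functions}\label{sec:sub}

A real function $\psi$ on the isomorphism classes of $\cC$ is \textbf{subadditive} if it is additive on direct sums and $\psi(M)\le\psi(M_1)+\psi(M_2)$ for each triangle $M_1\ra M\ra M_2$. The next statement is the core of the paper.

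\begin{prop}\label{prop:pos}
Let $\psi$ be subadditive and invariant under $\Theta$ and $G$. Suppose that $\psi(F_i[1]\{r\})\ge0$ for all accessible hearts, all $i$ and all $r\in I$. Then $\psi\ge0$.
\end{prop}

\proof Let $n(M)$ be the number of indecomposable summands of $\bigoplus M_r$ in $\bar\cT$. Put $|M|=\sum_{r,Q}\dim\Hom_{\bar\cT}(Q,M_r)$, with $Q$ running over the indecomposable objects. Then $n(M)\le|M|\le\kappa\,n(M)$ for a constant $\kappa$.

\emph{Step 1: a lower bound.} The cone of $M\an{-1}\ra M$ is an iterated extension of the $i_uM_r$ with $r-1<u\le r$. Up to $\Theta$, there are only finitely many objects $i_uQ$ with $Q$ indecomposable. So, for a constant $C'$,
\[
 0\le\psi(M)+\psi(M[1])=\psi(M)+\psi(M\an{-1})\le2\psi(M)+C'|M|.
\]
Suppose that $\psi$ takes a negative value. Then there is a least $c>0$ for which
\[
 e(M)=\psi(M)+c|M|
\]
is always non-negative, and the infimum of $e(M)/|M|$ is zero. For $f:M_2\ra M_1[1]$, let $d(f)$ be the sum of the ranks of the maps $\Hom(Q,\gr_rf)$. The extension $M$ defined by $f$ has $|M|\le|M_1|+|M_2|-d(f)$. Therefore
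\begin{equation}\label{eq:drop}
 0\le e(M)\le e(M_1)+e(M_2)-c\,d(f).
\end{equation}

\emph{Step 2: if $M$ is indecomposable and $n(M)\ge2$, then $e(M)\ge c\,n(M)/2$.} Modulo its radical, $\End(\gr M)$ is a product of matrix algebras whose sizes add up to $n(M)$. The algebra $\End M$ is local. In suitable bases, its image consists of upper triangular matrices with one repeated diagonal entry. Choose non-zero numbers $\lambda_1,\dots,\lambda_{n(M)}$ with sum zero. The functional $\lambda(a)=\sum\lambda_la_{ll}$ on $\End(\gr M)$ kills the image of $\End M$. By proposition \ref{prop:C}, it corresponds to $\gr f$ for some $f:M\ra M[1]$.

By naturality, $\Hom(Q,\gr_rf)$ is given by the bilinear form $\lambda(ab)$, for $a:Q\ra M_r$ and $b:M_r\ra Q$. Its rank is the multiplicity of $Q$ in $M_r$. So $d(f)=n(M)$, and \eqref{eq:drop} gives the claim.

Call an indecomposable $M$ with $n(M)=1$ a strand. Some indecomposable object has $e(M)<c|M|/3\kappa$. By step 2, it is a strand, and $e(M)<c/3$.

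\emph{Step 3: strands $M_1,M_2$ with $\gr M_1\cong\gr M_2$ and $e(M_1)+e(M_2)<c$ are isomorphic.} By \eqref{eq:drop}, every $f:M_2\ra M_1[1]$ has $\gr f=0$. By proposition \ref{prop:C}, an isomorphism $\gr M_1\ra\gr M_2$ lifts to $M_1\ra M_2$. Likewise its inverse lifts. The two composites are not nilpotent, so they are invertible.

\emph{Step 4: strands $M_1,M_2$ with $e(M_1),e(M_2)<c/3$ have $\Hom_\cC(M_2,M_1[1])=0$.} Let $M$ be an extension. By \eqref{eq:drop}, $\gr M\cong\gr M_1\oplus\gr M_2$ and $e(M)<2c/3$. By step 2, $M$ has a summand $M_1'\oplus M_2'$, where $M_k'$ is a strand with $\gr M_k'\cong\gr M_k$. By step 3, $M_k'\cong M_k$. Counting dimensions, $\Hom(M_2,M)\ra\End M_2$ is onto. So the extension splits.

\emph{Step 5.} Take a strand $M$ with $e(M)<c/3$. Then $\psi(M)<0$. All but one of its pieces lie in $\cN$, so $M\cong Q\{r\}$, where $Q$ is the total object. For $g,g'\in G$ and $k>0$, a morphism $gQ\ra g'Q[k]$ underlies a filtered morphism $gM\ra(\Theta^{k-1}g'M)[1]$. This vanishes in $\cC$ by step 4. Taking total objects is a functor on $\cC$, so the original morphism vanishes. Lemma \ref{lem:presilt} applies to $\bigoplus_ggQ$ and shows that $M$ is a sum of objects $F_i[1]\{r\}$. Thus $\psi(M)\ge0$, a contradiction. \qed

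\section{A local intersection number}\label{sec:int}

For $L,M\in\cF$ and $a\in\R$, set
\[
 H(a)=\bigoplus_{p\in\Z}\Hom_\cF(L[p]\an{p+a},M),\qquad\bar H(a)=\bigoplus_{p\in\Z}\Hom_\cC(L[p]\an{p+a},M).
\]
Replacing $M$ by $M[1]$ replaces $a$ by $a+1$. Lemma \ref{lem:seq} gives exact sequences
\begin{equation}\label{eq:R}
 R(a)\ra H(a)\ra\bar H(a)\ra R(a+1)\ra H(a+1).
\end{equation}
Assign degrees to morphisms between graded pieces as in section \ref{sec:light}. Then $H(a)$ is filtered by subquotients of the groups $\Hom(L_r,M_{r'}[k])$ of degree $\ge a$. Similarly, $R(a)^*$ is filtered by subquotients of the groups $\Hom(M_{r'},L_r[k])$ of degree $>3-a$. So all these spaces are finite-dimensional, $H(a)=0$ for $a\gg0$, and $R(a)=0$ for $a\ll0$. Write $h(a),\bar h(a)$ for the dimensions. For $0<s<1$, put
\[
 D_s(L,M)=\sum_{j\le0}(-1)^j\big(\bar h(s+j)-h(s+j)\big)-\sum_{j>0}(-1)^jh(s+j).
\]
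This is a finite sum and a step function of $s$.

\begin{defn}
The \textbf{local intersection number} of $L$ and $M$ is
\[
 \psi(L,M)=\pi\int_0^1D_s(L,M)\sin\pi s\,ds-\sum_{r,r'}\cos\pi(r'-r)\,([L_r],[M_{r'}]).
\]
\end{defn}

We shall use the square wave $\theta_s(x)=(-1)^{\lfloor x-s\rfloor+1}$ and the identity
\begin{equation}\label{eq:cos}
 \pi\int_0^1\theta_s(x)\sin\pi s\,ds=2\cos\pi x .
\end{equation}

\begin{lem}\label{lem:psi}
The number $\psi(L,M)$ depends only on the isomorphism classes of $L$ and $M$ in $\cC$. It is subadditive and $\Theta$-invariant in $M$.
\end{lem}

\proof Let $M'\ra M\ra N$ be a triangle with $N\in\cF_0$. The numbers $\bar h$ agree for $M$ and $M'$. By the long exact sequence for $H$,
\[
 D_s(L,M)-D_s(L,M')=-\sum_p(-1)^p\sum_{r'-r\ge p+s}\chi(L_r,N_{r'})=\frac12\sum_{r,r'}\theta_s(r'-r)\chi(L_r,N_{r'}).
\]
For the second equality, sum over $p$ from a very negative even integer and use $\sum_{r'}[N_{r'}]=0$. By \eqref{eq:cos}, this change cancels the change in the second term of $\psi$. The same computation applies to $L$.

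Invariance under $\Theta$ and additivity on sums are clear. A triangle $M_1\ra M\ra M_2$ in $\cC$ comes from one in $\cF$, on which the second term of $\psi$ is additive. The sum $D_s(L,M_1)+D_s(L,M_2)-D_s(L,M)$ telescopes to the rank of the connecting map from $\bar H(s)$ for $M_2$ to $\bar H(s+1)$ for $M_1$. This is non-negative. \qed

Given $E\in\cD$ and a ray whose limit phases lie in $I$, lemma \ref{lem:ray} provides a filtered object $\tilde E\in\cF_\cD$ with pieces $E_r$. Put $L=\rho\tilde E$. Write $w_0=w'+w_\fh$, with $w_\fh\in\fh_\C$ and $w'\perp\fh$. The next two lemmas relate $\psi$ to the derivative of the mass and to the self-extensions of $E$.

\begin{lem}\label{lem:test}
If the ray is aligned at $(\cH,r_0)$ with $r_0\in I$, then
\[
 \psi(L,F_i[1]\{r_0\})=\Re\big(e^{\pi ir_0}(\varpi_i,w_\fh)\big).
\]
\end{lem}

\proof By lemma \ref{lem:vanish}, $L_r$ has terms in $[r-r_0,r-r_0+2]$. By \eqref{eq:silt}, non-zero morphisms between $L_r$ and the piece $F_i[1]$, in either direction, have degree at most one. So $H(a)=0$ for $a>1$ and $R(a)=0$ for $a\le2$. Hence $D_s=0$. It remains to note that $[F_i[1]]=-\varpi_i$. \qed

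\begin{lem}\label{lem:global}
If the ray is real, then $\psi(L,L)\le\ext^*(E)-\an{w',\bar w'}$.
\end{lem}

\proof Use the subscript $\cD$ for the spaces attached in the same way to the pair $\tilde E,\tilde E$ in $\cF_\cD$ and $\cC_\cD$. They fit into a sequence \eqref{eq:R} with the same terms $R(a)$. By lemma \ref{lem:vanish} and \eqref{eq:silt}, non-zero morphisms between pieces of $L$ have degree at most two. So $H(a)=0$ for $a>2$ and $R(a)=0$ for $a\le1$. Thus
\begin{equation}\label{eq:Ds}
 D_s(L,L)=\dim\ker\big(R(s+1)\ra H(s+1)\big)+h(s+1).
\end{equation}

We claim that $H_\cD(s+1)\ra H(s+1)$ is onto. Let $A,A'$ be pieces of $\tilde E$, and let $k$ be such that $\Hom(A,A'[k])$ has degree $d>1$. Lift the triangle \eqref{eq:deep} for $\rho A'$ to a triangle $A''\ra A'\ra N$ in $\cD$. For $n\gg0$, we have $\Hom_\cT(\rho A,\rho A'[k])=\Hom(A,N[k])$. So the cokernel of $\rho$ on this group embeds in
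\[
 \Hom(A,A''[k+1])=\Hom(A'',A[1-k])^*=\Hom_{\cD/\cN}(A',A[1-k])^*.
\]
The last equality is the argument of lemma \ref{lem:seq} without filtrations. The last group has degree $1-d<0$, so it vanishes by lemma \ref{lem:vanish}. Also $\Hom(A,A'[k+1])=0$, since $d+1>2$. Hence the cone of $\Hom^\bullet(A,A')\ra\Hom^\bullet(\rho A,\rho A')$ has no cohomology of degree greater than one. The claim follows.

The map in \eqref{eq:Ds} factors through $H_\cD(s+1)$, and the kernel of $R(s+1)\ra H_\cD(s+1)$ has dimension $\bar h_\cD(s)-h_\cD(s)$. Using the claim,
\begin{equation}\label{eq:Ds2}
 D_s(L,L)\le\bar h_\cD(s)-h_\cD(s)+h_\cD(s+1).
\end{equation}

The maps $\tilde E\an a\ra\tilde E\an{a+1}$ give a long exact sequence
\[
 \cdots\ra J(a-1)\ra H_\cD(a+1)\ra H_\cD(a)\ra J(a)\ra H_\cD(a+2)\ra\cdots,
\]
where $J(a)$ is filtered by subquotients of the groups $\Hom(E_r,E_{r'}[k])$ of degree in $[a,a+1)$. By \eqref{eq:adj}, there is a similar sequence for $\bar H_\cD$, with morphisms taken in $\cD/\cN$. By lemma \ref{lem:vanish}, $\bar H_\cD(s)$ then injects into $\bar H_\cD(s-j)$ for all $j\ge0$. For large $j$, this is $H_\cD(s-j)=\Ext^*(E,E)$. So $\bar h_\cD(s)\le\ext^*(E)$.

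Again by lemma \ref{lem:vanish}, $h_\cD(s-1)=\ext^*(E)$, while $J(s+j)=0$ for $j\le-2$ and $H_\cD(s+j)=0$ for $j\ge2$. Taking Euler characteristics,
\[
 \ext^*(E)-2h_\cD(s)+2h_\cD(s+1)=\sum_j(-1)^{j+1}\dim J(s+j)=\sum_{r,r'}\theta_s(r'-r)\chi(E_r,E_{r'}).
\]
So \eqref{eq:Ds2} gives $2D_s(L,L)\le\ext^*(E)+\sum\theta_s(r'-r)\chi(E_r,E_{r'})$. Integrating by means of \eqref{eq:cos}, we obtain $\psi(L,L)\le\ext^*(E)-\an{w_0,\bar w_0}+\an{w_\fh,\bar w_\fh}$. \qed

\section{A bound on the mass}\label{sec:mass}

The two lemmas above concern different rays, so we first compare rays.

\begin{lem}\label{lem:indep}
Let $E\in\cD$ and take two rays in $U$. If $I$ contains the limit phases for both, the two filtered objects $\tilde E$ are isomorphic in $\cC_\cD$. In particular, $m_0$, $w'$ and the set of $r$ with $E_r\notin\cN$ depend only on $E$ and $U$.
\end{lem}

\proof Join the rays by a path of rays $\sigma_{u,\eps}$, with $0\le u\le1$. By lemma \ref{lem:ray}, the mass of $E$ is bounded on this family, so finitely many heavy classes $v$ occur among its stable factors. Enlarge $I$ to contain all phases of the $Z_0(v)$. This is harmless, since we can round the labels back to the original set afterwards. Choose a monotone retraction $\R\ra I$ which is constant near each label. Use it to label the Harder-Narasimhan factors of $E$ for $\sigma_{u,\eps}$.

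Fix $\eps$ small. At $u=0,1$, we get the two given filtered objects. For every $u$, the retraction is locally constant at the phase of each factor not in $\cN$. By (S3), a small change of $u$ refines the filtration and can change only the labels of pieces in $\cN$. So the class in $\cC_\cD$ is locally constant in $u$. The last statement follows by applying $\gr$. \qed

We can now prove theorem \ref{thm:1}, in a sharper form.

\begin{thm}\label{thm:main}
Let $E\in\cD$ satisfy $gE\cong E$ for all $g\in G$, and let $\eta>0$. There is a normalized $\sigma\in\Sigma$ at which
\begin{enumerate}
\item $m^2+|q|^2<2\ext^*(E)+\eta$, and
\item $\|w-w_+-y\|<\eta$ for some linear combination $y$ of roots $\delta$ with $|Z(\delta)|<\eta$.
\end{enumerate}
\end{thm}

\proof Let $O$ be the group of isometries of $\Lambda$ which commute with $G$ and preserve $P^+$. It acts on the symmetric space of positive planes in $\Lambda_\R^G$. Take the distance to an $O$-orbit, smooth it with a radial kernel of compact support, and rescale. This gives a smooth invariant function $p\ge0$ whose sublevel sets are compact modulo $O$, and which has $|dp(W)|\le|W|$ at the center of each chart $Z_0+W$. Fix a small $t>0$. Let $\mu$ be the infimum on $\Sigma$ of the normalized mass of $E$ plus $tp$.

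We first show that $\mu$ is attained at the end of a ray. Take a minimizing sequence $\sigma_k$. After passing to a subsequence, there are $\gamma_k\in O$ such that the $\gamma_k^{-1}$-translates of the positive planes converge, say to the plane of a normalized $\Omega_\infty$. Up to $\GL$, the point $\sigma_k$ lies in a chart centered at $\gamma_k\Omega_\infty$, with $W_k\ra0$. The constants of section \ref{sec:light} are the same for all these charts. In a chart, the mass and the normalized mass differ by a factor $1+O(|W|^2)$. Let $m_{0,k}$ be the limit mass on the ray through $\sigma_k$. By lemma \ref{lem:ray},
\[
 \mu\le m_{0,k}+tp(\Omega_\infty)\le\mu+o(1).
\]
The $m_{0,k}$ lie in a fixed closed discrete set, so the first inequality is an equality for some $k$. Take $\Omega_0=\gamma_k\Omega_\infty$, and let $U$ contain $\sigma_k$. By lemmas \ref{lem:ray} and \ref{lem:indep}, every ray in $U$ satisfies
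\begin{equation}\label{eq:min}
 \Re W(w_0)+t\,dp(W)\ge0 .
\end{equation}

The form $dp$ vanishes on the $W$ supported on $\fh$. Indeed, let $J$ be a $G$-orbit of simple roots. The longest element of its Weyl group lies in $O$, fixes $\Omega_0$, and negates $\sum_{j\in J}\alpha_j$. These sums span $\fh^G$.

Choose a real ray in $U$, and a set $I$ containing its limit phases. Put $\psi=\psi(\rho\tilde E,-)$. This function is $G$-invariant. Now take a ray aligned at $(\cH,r)$, with $r\in I$. Its pieces in $\cN$ have phases in $r+\Z$, so by lemma \ref{lem:indep} all its limit phases lie in $I$. By lemmas \ref{lem:indep}, \ref{lem:psi} and \ref{lem:test}, the inequality \eqref{eq:min} reads
\[
 \Re W'(w')+t\,dp(W')+\sum_ia_i\,\psi(F_i[1]\{r\})\ge0 .
\]
It holds for all small invariant $W'$ and $a_i>0$.

Let the $a_i$ tend to zero. As $w'$ is invariant, its component in $V'_\C$ has norm at most $t$. Now put $W'=0$ instead. The numbers $\psi(F_i[1]\{r\})$ are constant on $G$-orbits, so they are all non-negative. By proposition \ref{prop:pos}, $\psi\ge0$. By lemma \ref{lem:global}, $\an{w',\bar w'}\le\ext^*(E)$. So the projection of $w_0$ to the positive plane has squared norm at most $\ext^*(E)+t^2$.

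Take $t$ small, and let $\sigma$ be the normalization of a point near the end of the real ray. Then (1) follows from \eqref{eq:wplus}, and (2) holds with $y=w_\fh$. \qed

\section{Equivalences of K3 and Enriques surfaces}\label{sec:equiv}

From now on $G$ is a finite group of automorphisms of $X$. Let $\Sigma$ be the component of the fixed locus containing the $\sigma_{\beta,\omega}$ with invariant $\beta,\omega$. Write $\pt=v(\cO_x)$, and put $|\omega|=\sqrt{\omega^2}$ and $\hat\omega=\omega/|\omega|$. To normalize $\sigma_{\beta,\omega}$, we divide its central charge by $|\omega|$.

\begin{lem}\label{lem:point}
Let $F\in\cD$ have $v(F)=\pt$, $\End F=\C$ and $\dim\Ext^1(F,F)=2$. Then $F$ is a shifted skyscraper sheaf in each of the following cases.
\begin{enumerate}
\item The support of $F$ is finite.
\item The support of $F$ is not contained in the union of the $(-2)$-curves, and $F$ has normalized mass less than $1/10$ at some rational $\sigma_{\beta,\omega}$.
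\end{enumerate}
\end{lem}

\proof The support of $F$ is connected. Suppose that it is a point, or an irreducible curve of square zero. Then each non-zero cohomology sheaf $F^i$ has isotropic Mukai vector, so $\dim\Ext^1(F^i,F^i)\ge2$. On a surface, $\bigoplus\Ext^1(F^i,F^i)$ survives in the spectral sequence computing $\Ext^1(F,F)$. So $F$ is a shifted sheaf, and its Mukai vector makes it a skyscraper. This settles (1).

In case (2), $|\omega|>10$. Let $K$ be the sheaf in degree $-1$ of a cohomology object of $F$ for the heart of $\sigma_{\beta,\omega}$. As $K[1]$ is a subobject, $\Re Z(K)$ and $|\Im Z(K)|$ are less than $|\omega|/10$. The imaginary parts for the slope-stable factors of $K$ have a common sign. So such a factor, with Mukai vector $v=(r,c_1,*)$, has $(c_1-r\beta)^2<1$ by the Hodge index theorem. Therefore
\[
 \Re Z(v)=\frac{v^2+r^2\omega^2-(c_1-r\beta)^2}{2r}\ge\frac{\omega^2-3}2>\frac{|\omega|}{10}.
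\]
Hence $K=0$. The cohomology objects are thus sheaves. They have rank zero: by \eqref{eq:supp}, each stable factor $A$ of $F$ has $|\an{v(A),\pt}|\le\|v(A)\|\,\|\pt\|<1$.

So $F$ is torsion, and each curve in its support has $\hat\omega$-degree less than $1/10$. If the support is not a point, it contains an irreducible curve $C$ with $C^2\ge0$. By the Hodge index theorem, $C^2=0$. No other curve $C'$ of the support meets $C$, since that would give $2\le(2C+C')^2<9/100$. So the support is $C$, and the first paragraph applies. \qed

\begin{prop}\label{prop:pres}
An autoequivalence $\Phi$ which commutes with $G$ preserves $\Sigma$.
\end{prop}

\proof \emph{Step 1: a test object.} Let $A$ be an invariant ample class. Choose a compact neighborhood $\mathcal K$ of $\hat A$ in the unit hyperboloid on which $\hat\omega-\hat A/2$ is ample. Let $H$ be the union of the $G$-translates of a very general curve in a high multiple of $A$. It is reduced and connected. We take the multiple so high that $|H|>6|A|$, and that $\hat\omega\cdot H\le|H|+3/|H|$ forces $\hat\omega\in\mathcal K$. For a large integer $k$, let $\Delta$ be the union of $k^3$ very general $G$-orbits in $X$. Put
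\[
 E=\Phi(\cO_H)^{\oplus k^2}\oplus\bigoplus_{x\in\Delta}\Phi(\cO_x),\qquad\text{so that}\qquad\ext^*(E)=k^4(H^2+4)+4|G|k^3 .
\]

Here is what very general means. By (S1), there are only countably many functors $\Phi'=\Xi^{-1}\Phi$ with $\Xi$ preserving $\Stab^\dagger$. The support of the kernel of $\Phi'$ has a component dominating both factors, because $\Phi'$ is non-zero on $H^{2,0}$. So we may assume that, for all $\Phi'$ and $x\in\Delta$, the support of $\Phi'(\cO_x)$ is not contained in the countable union of the $(-2)$-curves. Let $B(\Phi')$ be the set of $x$ for which $\Phi'(\cO_x)$ is not a shifted skyscraper. It is closed, and on its complement $\Phi'(\cO_x)=\cO_{f(x)}[l]$ for a morphism $f$ and an integer $l$ \cite[Corollary 6.14]{Huy06}. Whenever $B(\Phi')\neq X$, we require it to miss $\Delta$ and to contain no component of $H$.

\emph{Step 2: general points.} Apply theorem \ref{thm:main} with $\eta=1$ to get $\sigma\in\Sigma$. Its conclusions also hold at all nearby normalized $\sigma_1\in\Stab^\dagger$. At $\sigma_1$, the mass of $E$ is $O(k^2)$. So $\Phi(\cO_H)$ has mass $O(1)$, and $\Phi(\cO_x)$ has mass $O(1/k)$ for some $x\in\Delta$. The constants depend only on $H^2$ and $|G|$.

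By (S4), the central charge of $\Phi^{-1}\sigma_1$ is, up to $\GL$, some $e^{\beta+i\omega}$ with $\omega$ in the positive cone. We have $1/|\omega|=O(1/k)$. Choose $\sigma_1$ so that $\beta,\omega$ are rational and $\omega$ is orthogonal to no divisor class of square $-2$. A product of reflections in $(-2)$-curves then makes $\omega$ ample. By (S4) and (S1), there is a $\Xi$ preserving $\Stab^\dagger$ such that $\Phi'=\Xi^{-1}\Phi$ fixes $\pt$, and $\Xi^{-1}\sigma_1$ is in the orbit of a rational $\sigma_{\beta,\omega}$.

By lemma \ref{lem:point}(2), $B=B(\Phi')$ is not all of $X$. The morphism $f$ is injective, hence birational, and so extends to an automorphism of $X$. Absorb $f$ and the shift into $\Xi$. Now $\Phi'(\cO_x)=\cO_x$ for $x\notin B$. By orthogonality, $\Phi'(\cO_x)$ is supported on $B$ for $x\in B$, and the support of $\Phi'(\cO_H)$ agrees with $H$ outside $B$. We transport $E$ and $\sigma_1$ by $\Xi^{-1}$.

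\emph{Step 3: the curve.} The stable factors of $\Xi^{-1}E$ are the $\cO_x$ for $x\in\Delta$, and those of $\Phi'(\cO_H)$. By \eqref{eq:supp}, their classes have norm $O(1)$, as do the roots occurring in $y$. Since $\|\pt\|=\sqrt2/|\omega|$, all these classes are orthogonal to $\pt$ for large $k$. So $\an{w-y,\pt}=0$. By \eqref{eq:wplus} and theorem \ref{thm:main}(2),
\[
 \frac{m-|q|}{2|\omega|}\le|\an{w_+,\pt}|\le\|\pt\| .
\]
Thus $|q|\ge m-3$, and theorem \ref{thm:main}(1) improves to $m\le\sqrt{\ext^*(E)+1}+3$. The mass of $\Phi'(\cO_H)$ is therefore at most $\sqrt{H^2+4}+O(1/k)$.

The cohomology sheaves of $\Phi'(\cO_H)$ are torsion, so they lie in the heart of $\sigma_{\beta,\omega}$. Their support cycles add up to $H+R$ with $R$ effective. The mass is at least the sum of the imaginary parts of their central charges. For large $k$, we get
\[
 \hat\omega\cdot(H+R)\le|H|+3/|H| .
\]
So $\hat\omega\in\mathcal K$, and every curve has $\hat\omega$-degree at least $1/(2|A|)>3/|H|$. Since $\hat\omega\cdot H\ge|H|$, we conclude that $R=0$. The support of $\Phi'(\cO_H)$ is connected, so it is $H$.

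\emph{Step 4: all points.} Suppose that $x\in B\setminus H$. The complexes $\Phi'(\cO_H)$ and $\Phi'(\cO_x)$ are orthogonal, and their supports meet within the finite set $H\cap B$. So the supports are disjoint. As $H$ is ample, $\Phi'(\cO_x)$ has finite support, which contradicts lemma \ref{lem:point}(1). Hence $B\subset H$ is finite, and the same lemma shows that it is empty. So $\Phi'$ is tensoring with a line bundle \cite[Corollary 5.23]{Huy06}.

It follows that $\Phi^{-1}\sigma_1$ is in the orbit of some $\sigma_{\beta,\omega}$ with $\hat\omega\in\mathcal K$ and $|\omega|\ge10$. This is a closed condition, and $\sigma_1$ can be taken arbitrarily near $\sigma$. So it holds for $\Phi^{-1}\sigma$. This point is $G$-invariant, and therefore lies in $\Sigma$. Since $\Phi$ permutes the components of the fixed locus of $G$ in the whole stability space, it preserves $\Sigma$. \qed

\begin{proof}[Proof of theorem \ref{thm:2}]
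It remains to see that $\Sigma$ is the whole fixed locus in $\Stab^\dagger$. A fixed point has the form $\Phi\sigma$, with $\sigma\in\Sigma$ and $\Phi$ a deck transformation. For $g\in G$, the deck transformations $g\Phi g^{-1}$ and $\Phi$ agree on $\sigma$, so they are equal. By proposition \ref{prop:pres}, $\Phi\sigma\in\Sigma$.
\end{proof}

To name generators we need a monodromy computation, which is familiar from \cite{Bri08}.

\begin{lem}\label{lem:mono}
In the setting of section \ref{sec:light}, suppose that the simple objects $S_i$ of an accessible heart $\cH$ are mutually orthogonal. Then a full rotation of $W|_\fh$ acts by $T^{\pm2}$, where $T=\prod T_{S_i}$.
\end{lem}

\proof Rotate $\Omega_0$ so that $Z_0$ takes no non-zero real value on $\Lambda$. Let $\sigma_{\eps,r}$ have $W=\eps e^{\pi ir}\sum(\varpi_i,-)$ and $\cH$ in phase $r$. For $r=0,1$, the heart $\cA_r=\cP_{\sigma_{\eps,r}}((0,1])$ does not depend on $\eps$. The objects of $\cA_1$ with $\Im Z=0$ are those of $\cH$, and $\cH[1]\subset\cA_0$.

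As $r$ increases, light phases increase at unit speed, and heavy ones move at speed $O(\eps)$. So an object $F\in\cA_0$ has $\sigma_{\eps,1}$-phases within $O(\eps)$ of $[0,2]$. Letting $\eps\ra0$, its $\cA_1$-cohomology lies in degrees $-1,0,1$, and the last object lies in $\cH$. That object vanishes, since $\Hom(F,\cH[-1])=0$. So $\cA_0$ is a tilt of $\cA_1$ with the same $\Im Z$. This forces $\cA_0=\an{\cH[1],{}^\perp\cH}$.

As the $S_i$ are simple in $\cA_1$, the triangle defining $T^{-1}$ shows that $T^{-1}\cA_1$ is the same heart. The central charges also agree. So $\sigma_{\eps,0}=T^{-1}\sigma_{\eps,1}$, and we apply this twice. \qed

\begin{proof}[Proof of corollary \ref{cor:1}]
The listed functors commute with $\iota^*$ and act trivially on cohomology. Conversely, by theorem \ref{thm:2} and (S1), any such autoequivalence is the monodromy of a loop in the invariant part of $P_0^+$. The invariant part of $P^+$ is homotopy equivalent to a circle, whose monodromy is $[\pm2]$. So it is enough to consider small loops around general points of the hyperplanes.

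At such a point $\fh^G$ is a line. The simple objects then form one orbit, $\{S\}$ or $\{S,\iota^*S\}$. In the second case, $\dim\Ext^1(S,\iota^*S)=\an{v(S),\iota^*v(S)}$ is $0$ or $1$. For a divisor $D$ on $X$, the class $D+\iota^*D$ is pulled back from the even lattice of $Y$, so its square is divisible by four. Hence $D\cdot\iota^*D$ is even, and so is $\an{v(S),\iota^*v(S)}$. Thus $S$ and $\iota^*S$ are orthogonal, and lemma \ref{lem:mono} applies in both cases.
\end{proof}

The same proof, with trivial $G$, gives one more statement.

\begin{cor}
On any complex projective K3 surface, the autoequivalences acting trivially on cohomology are generated by $[2]$ and the squares of spherical twists.
\end{cor}

\begin{thebibliography}{BPPW22}

\bibitem[Ami09]{Ami09} C. Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier 59 (2009).

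\bibitem[AGH19]{AGH19} B. Antieau, D. Gepner, J. Heller, \emph{K-theoretic obstructions to bounded t-structures}, Invent. Math. 216 (2019).

\bibitem[Bal09]{Bal09} M. R. Ballard, \emph{Equivalences of derived categories of sheaves on quasi-projective schemes}, arXiv:0905.3148.

\bibitem[BDL21]{BDL21} A. Bapat, A. Deopurkar, A. M. Licata, \emph{Spherical objects and stability conditions on 2-Calabi--Yau quiver categories}, arXiv:2108.09155.

\bibitem[BB17]{BB17} A. Bayer, T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).

\bibitem[BM14]{BM14} A. Bayer, E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014).

\bibitem[Bri08]{Bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[BM17]{BM17} T. Bridgeland, A. Maciocia, \emph{Fourier--Mukai transforms for quotient varieties}, J. Geom. Phys. 122 (2017).

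\bibitem[BPPW22]{BPPW22} N. Broomhead, D. Pauksztello, D. Ploog, J. Woolf, \emph{Partial compactification of stability manifolds via massless semistable objects}, preprint, 2022.

\bibitem[HW22]{HW22} W. Hara, M. Wemyss, \emph{Spherical objects in dimensions two and three}, arXiv:2205.11552.

\bibitem[Har12]{Har12} H. Hartmann, \emph{Cusps of the K\"ahler moduli space and stability conditions on K3 surfaces}, Math. Ann. 354 (2012).

\bibitem[Huy06]{Huy06} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[HMS09]{HMS09} D. Huybrechts, E. Macr\`i, P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).

\bibitem[Kem78]{Kem78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[MMS09]{MMS09} E. Macr\`i, S. Mehrotra, P. Stellari, \emph{Inducing stability conditions}, J. Algebraic Geom. 18 (2009).

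\bibitem[Muk87]{Muk87} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in Vector bundles on algebraic varieties, Tata Institute, 1987.

\bibitem[Orl97]{Orl97} D. Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. 84 (1997).

\bibitem[Plo07]{Plo07} D. Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. 216 (2007).

\bibitem[Rie05]{Rie05} G. Riera, \emph{A formula for the Weil--Petersson product of quadratic differentials}, J. Anal. Math. 95 (2005).

\bibitem[Tho97]{Tho97} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem[Pre1]{Comp} \emph{Connected components of spaces of stability conditions on twisted K3 surfaces}, arXiv:2612.44494.

\bibitem[Pre2]{Contr} \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.

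\end{thebibliography}
\end{document}
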